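\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\hP}{\widehat P}
\newcommand{\hE}{\widehat E}
\newcommand{\dep}{\operatorname{dep}}

\begin{document}

\title[0-1 law for arbitrary i.i.d.\ RWRE]
{The directional zero-one law for random walks in arbitrary i.i.d.\ random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{2020 Mathematics Subject Classification.} Primary 60K37, secondary 60F20.}
\thanks{\textit{Key words:} Random environment, zero-one law, degenerate environment, unbounded jumps, law of large numbers.}

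\begin{abstract}
We prove that a random walk in an i.i.d.\ random environment on $\Z^d$, $d\ge1$, is transient in a given direction with probability zero or one. There is no other hypothesis: no ellipticity, no irreducibility, and no bound or moment condition on the jumps. The proof also covers uniformly elliptic, finitely dependent environments with arbitrary jumps. We deduce that in every i.i.d.\ environment with bounded jumps the walk has a deterministic velocity. An example shows that finite dependence alone is not enough.
\end{abstract}

\maketitle

\section{Introduction}

We consider random walks in random environments (RWRE) with no restriction on the steps. Let $d\ge1$ and let $|\cdot|$ be the Euclidean norm. An \emph{environment} is a stochastic matrix $\om=(\om(x,y))_{x,y\in\Z^d}$, and the probability vector $\om(x,x+\cdot)$ is its \emph{row} at $x$. The environment is sampled from a law $\PP$ with expectation $\EE$. It is \emph{i.i.d.}\ or \emph{stationary} if the field of rows is. It is \emph{finitely dependent} if, for some constant, the rows in any two sets further apart than this constant are independent. It is \emph{elliptic} if a.s.\ $\om(x,y)>0$ whenever $|x-y|=1$, and \emph{uniformly elliptic} if these entries are a.s.\ at least some constant $\kappa_0>0$. It has \emph{bounded jumps} if for some constant $\varrho$ a.s.\ $\om(x,y)=0$ whenever $|x-y|>\varrho$.

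The \emph{quenched} law $P_{x,\om}$ is the law of the Markov chain $(X_t)_{t\ge0}$ with transition matrix $\om$ and starting point $x$. The \emph{annealed} law is $P_x:=\EE[P_{x,\om}[\,\cdot\,]]$, which we also regard as the joint law of environment and walk. For $\ell\in\R^d\setminus\{0\}$ put
\[A_\ell:=\{X_t\cdot\ell\to\infty\text{ as }t\to\infty\}.\]

Kalikow \cite{Ka81} showed that $P_0[A_\ell\cup A_{-\ell}]\in\{0,1\}$ for nearest-neighbor walks in uniformly elliptic i.i.d.\ environments. The question whether $P_0[A_\ell]$ itself must be 0 or 1 goes back to the same paper. For $d=2$, Zerner and Merkl \cite{ZM01} answered it for elliptic i.i.d.\ nearest-neighbor environments, and Zerner \cite{Ze07} shortened their proof. Still in the plane, Holmes and Salisbury \cite{HS14} removed ellipticity for nearest-neighbor steps, and Slonim \cite{Sl24} allowed bounded jumps under an irreducibility assumption. For $d\ge3$ the law was recently obtained for nearest-neighbor walks in two preprints of OpenAI, one on elliptic i.i.d.\ environments \cite{OA26a} and one on uniformly elliptic, finitely dependent ones \cite{OA26b}. In environments that are only mixing it can fail \cite{BZZ06,He13}.

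Our main result contains all of these zero-one laws for $A_\ell$. In the i.i.d.\ case it removes every assumption on the law of a row.

\begin{theorem}\label{main}
Let $d\ge1$ and $\ell\in\R^d\setminus\{0\}$. Suppose that the environment, whose jumps may be arbitrary, is
\begin{itemize}
\item[(a)] i.i.d., or
\item[(b)] stationary, finitely dependent and uniformly elliptic.
\end{itemize}
Then $P_0[A_\ell]\in\{0,1\}$.
\end{theorem}

\begin{corollary}\label{lln}
For every i.i.d.\ environment with bounded jumps, $X_t/t$ converges $P_0$-a.s.\ to a deterministic vector.
\end{corollary}

For nearest-neighbor walks without ellipticity, the existence of a possibly random limit is proved in \cite{HS14}. The limit was known to be deterministic if $d=2$ \cite{HS14}, or if all rows are mixtures of two fixed probability vectors \cite{HS26}. In the elliptic nearest-neighbor case this follows from \cite{OA26a}.

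We briefly describe the earlier proofs, since ours builds on them. They assume that both $A_\ell$ and $A_{-\ell}$ have positive probability and make two walks of opposite types meet. At the meeting point, the quenched probability of escaping in direction $-\ell$ should then be both small and not small. In \cite{ZM01,Ze07} the meeting is forced by planarity. In \cite{OA26a} the second walk is started next to the endpoint of the first; a related gluing appears in \cite{Be08}. The resulting dependence is controlled by the running maxima of the conditional probabilities of the possible endpoints, and the paths are moved into a common environment only up to their first contact. This gives a lower bound on the number of scales at which contacts occur, which contradicts an upper bound obtained from entropy. We take from \cite{OA26a} the endpoint martingales, the transfer at the first contact, and the idea of using increments of entropy. As in \cite{OA26b}, contact means proximity when the environment is dependent.

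The argument of \cite{OA26a} starts from the integrability of the width and the radius of a regeneration piece, and its proof of this uses bounded steps and ellipticity. We replace it with three new ingredients. First, an upward and a downward path can be concatenated in either order, with the same weight and the same endpoint (Lemma \ref{swap}). This confines the walk to cones and gives a weak polynomial tail bound, however heavy the jumps are. Second, a walk started far ahead is unlikely to hit a given site, even without ellipticity (Lemma \ref{hit}). Third, we bound the endpoint martingales by entropy scale by scale, and average over the length of the first walk. This excludes every position of the first contact at once, and it needs only the weak tail bound.

Section 2 contains the proof of Theorem \ref{main}, which does not rely on any of the results quoted above. Corollary \ref{lln} is proved in Section 3. In Section 4 we show that ellipticity cannot simply be omitted from (b).

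\section{A proof of Theorem \ref{main}}

We may assume $|\ell|=1$. We call $\ph(x):=x\cdot\ell$ the \emph{height} of $x$. We write $P:=P_0$, with expectation $E$, and $A_\pm:=A_{\pm\ell}$. The filtration $\F_t:=\sigma(X_0,\dots,X_t)$ does not include the environment. The shifted path is $X^{(t)}:=(X_{t+s}-X_t)_{s\ge0}$.

\subsection*{A common setting for (a) and (b)}
Given an integer $R\ge0$, call $U,U'\subseteq\Z^d$ \emph{separated} if $|x-y|>R$ for all $x\in U$, $y\in U'$. We shall prove the zero-one law for all stationary environments such that, for some $R\ge0$ and $\kappa\in(0,1]$, the rows in separated sets are independent and a.s.
\begin{equation}\label{reg}
\om(x,y)\ge\kappa\ \text{ if }0<|x-y|\le R,\qquad
\om(x,y')\ge\kappa\,\om(x,y)\ \text{ if }|y-y'|\le R.
\end{equation}
Case (a) is the case $R=0$, $\kappa=1$, in which (\ref{reg}) is void.

To reduce (b) to this setting we use the coin tossing of Comets and Zeitouni \cite{CZ04}. Put $\theta:=d\kappa_0\le1/2$ and write $\om=\theta\om_0+(1-\theta)\om'$, where $\om_0$ is the kernel of simple random walk. Then $\om'$ is stochastic and $\om'(x,y)\ge\kappa_0/2$ for $|x-y|=1$. Generate each step by tossing an independent coin, using $\om_0$ on heads (probability $\theta$) and $\om'$ on tails. The positions at which tails is tossed form a RWRE in the environment
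\[\tilde\om(x,y):=\sum_u\om'(x,u)\,\nu(y-u),\qquad\text{where }\ \nu:=\sum_{j\ge0}(1-\theta)\theta^j\om_0^j(0,\cdot).\]
Its starting point has law $\nu$ and is independent of $\om$. If the original walk visits a half-space $\{\ph\le u\}$ infinitely often, then a.s.\ tails is tossed at infinitely many of these visits. So a.s.\ $A_\ell$ holds for both walks or for neither. Each row of $\tilde\om$ is a fixed function of the corresponding row of $\om$. Finally, $\nu(y+e)\ge(\kappa_0/2)\nu(y)$ for $|e|=1$, so $\tilde\om$ satisfies (\ref{reg}) for any given $R$ if $\kappa$ is small.

\subsection*{Weights and records}
Fix $v\in\Z^d$ such that
\begin{equation}\label{v}
|y|\le2\ph(y)\quad\text{for all $y\in\R^d$ with }|y-v|\le R,
\end{equation}
taking $v=0$ if $R=0$. Then $\ph(v)\ge R$. After decreasing $\kappa$ we may assume that a.s.
\begin{equation}\label{move}
\om(x,y\pm v)\ge\kappa\,\om(x,y)\quad\text{for all }x,y.
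\end{equation}

For a finite path $\gamma=(\gamma_0,\dots,\gamma_t)$ let
\[\dep\gamma:=\{\gamma_0,\dots,\gamma_{t-1}\},\qquad \pi_\om(\gamma):=\prod_{s<t}\om(\gamma_s,\gamma_{s+1}),\qquad w(\gamma):=\EE[\pi_\om(\gamma)].\]
The weight $w$ is translation invariant, and
\begin{equation}\label{prod}
\EE[\pi_\om(\gamma)\pi_\om(\beta)]=w(\gamma)w(\beta)\quad\text{if $\dep\gamma$ and $\dep\beta$ are separated.}
\end{equation}
Similarly, let $T$ be an $(\F_t)$-stopping time and $G$ an event on which the path stays in a set $U$. Summing over the values of $(X_0,\dots,X_T)$ gives
\begin{equation}\label{restart}
P[X^{(T)}\in G\mid\F_T]=P[G]
\end{equation}
on the event that $T<\infty$ and $X_T+U$ is separated from $\{X_s:s<T\}$. For any event $G$ of the path, stationarity and the quenched Markov property give:
\begin{equation}\label{null}
\text{if $P[G]=0$, then a.s.\ no $X^{(t)}$ belongs to $G$.}
\end{equation}

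A time $t\ge1$ is a \emph{new maximum} if $\ph(X_t)>\max_{s<t}\ph(X_s)$, and a \emph{record} if $\ph(X_t)>\max_{s<t}\ph(X_s)+R$. New minima and downward records are defined by reversing $\ell$. At a record, (\ref{restart}) applies with $U=\{\ph\ge0\}$. By (\ref{move}), given $\F_t$, the time $t+1$ is a record with at least $\kappa$ times the probability that it is a new maximum. By the conditional Borel--Cantelli lemma, a path with infinitely many new maxima therefore a.s.\ has infinitely many records.

Consequently, if $P[G]>0$ and the path stays in $\{\ph\ge0\}$ on $G$, then a.s.
\begin{equation}\label{trial}
\text{infinitely many new maxima}\ \Longrightarrow\ X^{(t)}\in G\text{ for infinitely many records }t.
\end{equation}
Indeed, the event that $X^{(s)}\in G$ for some record $s\ge s_0$ has conditional probability at least $P[G]$ given $\F_t$ whenever $t\ge s_0$ is a record. So (\ref{trial}) follows from L\'evy's zero-one law.

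For the rest of this section we assume, aiming at a contradiction, that
\[0<P[A_+]<1.\]
Let $D_\pm:=\inf\{t\ge1:\pm\ph(X_t)\le0\}$. We first need Kalikow's law in the present generality.

\begin{lemma}\label{kalikow}
We have $P[A_+\cup A_-]=1$ and $P[D_\pm=\infty]>0$. In particular, $\{D_\pm=\infty\}\subseteq A_\pm$ a.s.
\end{lemma}

\begin{proof}
On $A_+$ there is a last time at which the height is minimal. So $P[D_+=\infty,A_+]>0$ by (\ref{null}). By (\ref{trial}), infinitely many new maxima a.s.\ imply $A_+$. Also by (\ref{trial}), the event $\{\inf_t\ph(X_t)\ge0,\ \sup_t\ph(X_t)<\infty\}$ is null, since otherwise $A_+$ would be null. Hence a.s.\ on $A_+^c$ the supremum of the height is attained, while by (\ref{null}) the infimum is not. In particular there are infinitely many new minima.

Shifting to a time of maximal height, we see from (\ref{null}) that for some $\eps>0$ the event $G:=\{\sup_t\ph(X_t)\le0,\ \inf_t\ph(X_t)\le-\eps\}$ has positive probability. By (\ref{trial}) for $-\ell$, a.s.\ on $A_+^c$ we have $X^{(t)}\in G$ for infinitely many downward records $t$. The heights at these times converge to the infimum of the height and exceed it by at least $\eps$, so they tend to $-\infty$. None of them is exceeded later, so $A_-$ holds. Thus $P[A_-]=1-P[A_+]>0$, and $P[D_-=\infty]>0$ follows as for $D_+$.
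\end{proof}

\subsection*{Exchanging two paths}
Put
\[b(r):=\sum_\pm P\Big[D_\pm<\infty,\ \max_{t\le D_\pm}|X_t|\ge r\Big],\]
and note that $b(r)\to0$ as $r\to\infty$. For $0\in U\subseteq\Z^d$ let $T_U$ be the exit time from $U$. Let $\Delta_\pm(U,r)$ be the probability of the event
\[T_{\pm U}<\infty,\quad T_{\pm U}\le D_\pm,\quad |X_{T_{\pm U}}|\ge r,\quad \{X_{T_{\pm U}}\}\text{ is separated from }\pm(U+U).\]

\begin{lemma}\label{swap}
$\Delta_+(U,r)\,\Delta_-(U,r)\le b(r)$.
\end{lemma}

\begin{proof}
Let $\gamma$ and $\beta$ be paths from 0, stopped at $T_U$ and $T_{-U}$, which realize the two events. Let $x$ and $y$ be their endpoints. Then $x-U$ is separated from $U$, and $y+U$ is separated from $-U$. By (\ref{prod}), both concatenations $\gamma\beta$ and $\beta\gamma$ have weight $w(\gamma)w(\beta)$. Both end at $x+y$.

If $\ph(x+y)\le0$, every trajectory beginning with $\gamma\beta$ belongs to the event with sign $+$ in the definition of $b(r)$. Otherwise every trajectory beginning with $\beta\gamma$ belongs to the event with sign $-$. In either case the trajectory determines the pair $(\gamma,\beta)$, since both paths end at exit times. Now sum over all pairs.
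\end{proof}

For $B\ge2$ consider the cone $K=K_B:=\{x\in\Z^d:|x|\le B\ph(x)\}$. It satisfies $K+K=K$.

\begin{lemma}\label{cone}
If $B$ is large enough, then $P[D_\pm=T_{\pm K}=\infty]>0$ for both signs.
\end{lemma}

\begin{proof}
Let $p_0:=\min_\pm P[D_\pm=\infty]$ and $e_\pm:=P[T_{\pm K}<D_\pm]$. It suffices to show that $e_\pm\le p_0/2$. Every site of positive height lies in $K_B$ for large $B$. Hence
\[r_B:=\min\big(B,\ \inf\{|x|:x\in\Z^d\setminus K_B,\ \ph(x)>0\}\big)-|v|\longrightarrow\infty\quad(B\to\infty).\]
If $x\notin K$, then $\{x-v\}$ is separated from $K$, since otherwise (\ref{v}) would give $x\in K+K$. So moving the exit point by $\mp v$ and using (\ref{move}) gives $\kappa e_\pm\le\Delta_\pm(K,r_B)$.

By Lemma \ref{swap}, $\kappa^2e_+e_-\le b(r_B)$. So for large $B$ one of the two numbers, say $e_-$, is at most $p_0/2$. Then with probability at least $p_0/2$ the walk stays in $-K$ and its height tends to $-\infty$. By (\ref{restart}) we may append such a trajectory at time $T_K$ to any path counted by $\Delta_+(K,r_B)$. This gives $\Delta_+(K,r_B)\,p_0/2\le b(r_B)$. Hence also $e_+\le p_0/2$ if $B$ is large.
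\end{proof}

\subsection*{Regeneration}
Fix such a $B$ and put $\Gamma:=K\setminus\{0\}$. Then $\Gamma+\Gamma\subseteq\Gamma$, and $\ph\ge1/B$ on $\Gamma$. Define
\[D:=\inf\{t\ge1:X_t\notin\Gamma\},\qquad p_+:=P[D=\infty]>0,\qquad \hP=\hP_+:=P[\,\cdot\mid D=\infty].\]
A record $t$ is a \emph{regeneration time} if $X_s\in X_t+\Gamma$ for all $s>t$. By (\ref{trial}) there are $\hP$-a.s.\ infinitely many such times $\tau_1<\tau_2<\dots$. Put $\tau_0:=0$ and $S_i:=X_{\tau_i}$, and let $\zeta_i$ be the number of records in $(\tau_{i-1},\tau_i]$. Reversing $\ell$ defines $p_-$, $\hP_-$ and the corresponding regeneration times. Let $p:=\min(p_+,p_-)$.

The next lemma adapts the renewal structure of \cite{SZ99}; the record count is as in \cite[Section 2]{OA26a}.

\begin{lemma}\label{regen}
Under $\hP$ the pieces $(X_{\tau_{i-1}+s}-S_{i-1})_{0\le s\le\tau_i-\tau_{i-1}}$, $i\ge1$, are i.i.d. So are the $\zeta_i$, and $\hE[\zeta_1]\le1/p_+$.
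\end{lemma}

\begin{proof}
Let $\gamma$ be a possible first piece, of length $t$. Since $\Gamma+\Gamma\subseteq\Gamma$, the event that $D=\infty$ and the first piece is $\gamma$ equals the event that $X$ begins with $\gamma$ and $X^{(t)}\in\{D=\infty\}$. By (\ref{restart}),
\[\hP[\text{the first piece is }\gamma,\ X^{(\tau_1)}\in G]=w(\gamma)\hP[G].\]
The records and regeneration times of $X^{(\tau_1)}$ correspond to those of $X$ after $\tau_1$. So the i.i.d.\ statements follow by induction.

Let $\rho_k$ be the $k$-th record. By (\ref{restart}), $\hP[\rho_k\text{ is a regeneration time}]=P[\rho_k<D]\ge p_+$ for all $k$. The elementary renewal theorem gives $1/\hE[\zeta_1]\ge p_+$.
\end{proof}

A second application of Lemma \ref{swap} gives the only information on the size of the jumps that we need.

\begin{lemma}\label{tail}
There is $c>0$ such that, for at least one of the two signs, $\hP_\pm[|S_1|>a]\le a^{-c}$ for arbitrarily large $a$.
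\end{lemma}

\begin{proof}
Let $u_\pm(h):=\hE_\pm[\#\{i\ge0:\pm\ph(S_i)<h\}]\ge1$ and $U:=\{0\le\ph<h\}$. By Lemma \ref{swap}, for each large $h$ one of the numbers $\Delta_\pm(U,h)$ is at most $p/2$. Suppose it is the one with sign $+$. On $\{D=\infty\}$ the walk a.s.\ leaves $U$ upwards, and sites higher than $3h$ are separated from $U+U$. Therefore
\[P[T_U<D,\ h\le\ph(X_{T_U})\le3h]\ge p/2.\]
Moving the exit point by $v$ keeps it in $\Gamma$ and makes $T_U$ a record, of height at most $4h$ when $h$ is large. By (\ref{move}) and (\ref{restart}), with $\hP_+$-probability at least $\kappa p/2$ some $S_i$ has height in $[h,4h]$. Restarting $(S_i)$ at the first such index gives $u_+(5h)\ge(1+\kappa p/2)u_+(h)$.

Whichever the sign, we obtain for all large $h$
\[u_+(5h)u_-(5h)\ge(1+\kappa p/2)\,u_+(h)u_-(h).\]
So there are $c'>0$ and a sign such that $u_\pm(h)\ge h^{c'}$ for arbitrarily large $h$. By comparison with the waiting time for a single increment of height at least $h$,
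\[\hP_\pm[|S_1|>Bh]\le\hP_\pm[\pm\ph(S_1)\ge h]\le1/u_\pm(h).\]
The claim follows with $c=c'/2$.
\end{proof}

Replacing $\ell$ by $-\ell$ if necessary, we assume that Lemma \ref{tail} holds with the sign $+$.

\begin{lemma}\label{hit}
$\sup\{P_z[X\text{ visits }0]:\ph(z)\ge h\}\to0$ as $h\to\infty$.
\end{lemma}

\begin{proof}
Otherwise there are $z_k$ with $\ph(z_k)\to\infty$ such that $g_k(\om):=P_{z_k,\om}[X\text{ visits }0]$ converges weakly in $L^2(\PP)$ to some $g$ with $\EE[g]>0$. Let
\[\psi_x(\om):=P_{x,\om}[X_t\in x+\Gamma\text{ for all }t\ge1].\]
A stationary, finitely dependent field is mixing, so $\EE[g\psi_x]\to p_+\EE[g]>0$ as $|x|\to\infty$. We can therefore fix a path $\gamma$ from 0, with $w(\gamma)>0$, which ends with a record at a site $x$ satisfying $\EE[g\psi_x]>0$. We claim that for some $c_x>0$ and all $k$,
\begin{equation}\label{divert}
P_{z_k}[X\text{ visits }x,\ A_+]\ge c_x\,\EE[g_k\psi_x].
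\end{equation}

If $R\ge1$, this follows from the quenched Markov property, because (\ref{reg}) bounds $\om(0,x)$ below by a positive constant. If $R=0$, let $g_k'\ge g_k$ be the quenched probability of visiting $\dep\gamma$ from $z_k$. From any site of $\dep\gamma$, the walk follows the rest of $\gamma$ with probability at least $\pi_\om(\gamma)$. Neither $g_k'$ nor $\psi_x$ depends on the rows in $\dep\gamma$. So the left side of (\ref{divert}) is at least
\[\EE[g_k'\,\pi_\om(\gamma)\,\psi_x]=w(\gamma)\,\EE[g_k'\psi_x]\ge w(\gamma)\,\EE[g_k\psi_x].\]

The right side of (\ref{divert}) has a positive limit. The left side is at most $P[A_+,\ \inf_t\ph(X_t)\le\ph(x)-\ph(z_k)]$, which tends to 0. This is a contradiction.
\end{proof}

\subsection*{Choice of the parameters}
Fix $\eps\in(0,1)$. From now on $C$ denotes finite constants which may change from line to line but do not depend on $\eps$, or on the numbers $a,N,n,m$ introduced below.

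Regeneration times are not stopping times, so we use an adapted substitute for their number. A record $s\le t$ is \emph{intact} at time $t$ if $X_u\in X_s+\Gamma$ for all $s<u\le t$. Let $I(t)$ be the largest number of records that are simultaneously intact at some time up to $t$. The process $I$ is adapted and nondecreasing. It increases only at records, and then by one.

On $\{D=\infty\}$, the records intact at a time in $(\tau_{i-1},\tau_i]$ are $\tau_1,\dots,\tau_{i-1}$ and at most $\zeta_i$ others. Hence $n\le I(\tau_n)\le\max_{i\le n}(i-1+\zeta_i)$. Since $\zeta_1$ is integrable, we can fix an integer $m_0\ge1$ with
\begin{equation}\label{m0}
\hP[I(\tau_n)>n+m_0]\le\sum_{k\ge0}\hP[\zeta_1>m_0+k]\le\eps\quad\text{for all }n\ge1.
\end{equation}
Then we fix an integer $t_0\ge1$ with
\begin{equation}\label{t0}
m_0\,P[t_0<D<\infty]\le\eps^9.
\end{equation}

Next let $a$ be one of the large numbers from Lemma \ref{tail}. At the end we let $a\to\infty$ with $\eps,m_0,t_0$ fixed. Let $\mu_i$ be the $i$-th convolution power of $\hP[S_1\in\cdot\mid|S_1|\le a]$, and let $H_i$ be its Shannon entropy. Then $0=H_0\le H_1\le\dots$ and $H_i\le d\log(2ia+1)$. So for $N_1:=\lfloor a^{c/2}\rfloor$ we have $H_{N_1}\le C_1\log(N_1+1)$, where $C_1>0$ depends only on $c$ and $d$.

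Let $N$ minimize $H_i-2C_1\log(i+1)$ over $0\le i\le N_1$. The minimum is at most $-C_1\log(N_1+1)$. Hence $N+1\ge\sqrt{N_1+1}$, and $N\to\infty$ as $a\to\infty$. By minimality and monotonicity,
\begin{equation}\label{entropy}
H_n-H_{m-1}\le2C_1\log\frac{N+1}{m}\quad\text{for }1\le m\le n\le N.
\end{equation}
Moreover, the events $\Omega_n:=\{D=\infty,\ |S_i-S_{i-1}|\le a\text{ for }1\le i\le n\}$ satisfy
\begin{equation}\label{trunc}
\hP[\Omega_n^c]\le a^{-c/2}\quad\text{for }n\le N.
\end{equation}

In what follows, $n$ is an integer in $(N/2,N]$, and $m\le N$ ranges over $1,2,4,8,\dots$. Put
\[\eta=\eta_m:=\eps\,(m/N)^{1/9},\qquad\text{so that}\quad\sum_m\eta_m\le C\eps.\]
Choose $h=h_m>0$, independently of $n$, such that
\begin{equation}\label{quantile}
\hP[\ph(S_{2m})>h]\le\eta\le\hP[\ph(S_{2m})\ge h].
\end{equation}

\subsection*{Endpoint martingales}
For $m\le n$ and $z\in\Z^d$ define
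\[f_z:=\mathbf 1_{\Omega_{n-m+1}}\,\mu_{m-1}(z-S_{n-m+1}),\qquad M_z(t):=E[f_z\mid\F_t],\qquad V(t):=\sum_z\max_{s\le t}M_z(s).\]
For a path $\gamma$ from 0 of length $t$ and positive weight, let $M_z(\gamma)$ be the value of $M_z(t)$ on the event that $X$ begins with $\gamma$.

\begin{lemma}\label{mart}
For every such $\gamma$,
\begin{equation}\label{post}
P[X\text{ begins with }\gamma,\ \Omega_n,\ t\le\tau_{n-m+1},\ S_n=z]\le w(\gamma)M_z(\gamma).
\end{equation}
Moreover, $P[V(\infty)>\eta^{-2}]\le C\eta$.
\end{lemma}

\begin{proof}
On $\{D=\infty\}$, the event that $X$ begins with $\gamma$ and $t\le\tau_{n-m+1}$ is determined by the first $n-m+1$ pieces. Given these pieces, the probability that the next $m-1$ increments have norm at most $a$ and lead to $z$ is at most $\mu_{m-1}(z-S_{n-m+1})$. So the left side of (\ref{post}) is at most $E[f_z;\,X\text{ begins with }\gamma]$, which is the right side.

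Now let $E[f_z]>0$, and put $f:=f_z/E[f_z]$ and $f^*:=\sup_tE[f\mid\F_t]$. Both are bounded, and $f^*\ge1$. Doob's inequality gives $uP[f^*>u]\le E[f;f^*>u]$. Divide by $u$, integrate over $u\ge1$, and use $x\log y\le x\log x+y/e$. This yields
\[E[f^*]\le1+E[f\log f^*]\le1+E[f\log f]+E[f^*]/e,\]
so $E[f^*]\le2(1+E[f\log f])$.

Let $p':=P[\Omega_{n-m+1}]$. Then $E[f_z]=p'\mu_n(z)$, and $\sum_zf_z\log f_z=-H_{m-1}$ on $\Omega_{n-m+1}$. Multiplying the last bound by $E[f_z]$ and summing over $z$, we get
\[E[V(\infty)]\le2p'\big(1-\log p'+H_n-H_{m-1}\big)\le C\big(1+\log(N/m)\big)\le C/\eta,\]
where we used (\ref{entropy}). Markov's inequality finishes the proof.
\end{proof}

\subsection*{The first contact}
Under $Q:=P\times P$ let $X$ and $Y$ be independent annealed walks from 0, so that they move in \emph{independent} environments. The symbols $D,\tau_i,S_i,I,V$ continue to refer to $X$. Let
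\[W:=\{D=\infty\text{ and }Y_s\in-\Gamma\text{ for all }s\ge1\},\qquad\text{so that}\quad Q[W]\ge p^2.\]
On $W$ let $\beta$ be the path $S_n+Y$, stopped when it first enters $\{\ph\le0\}$. This happens after a positive and a.s.\ finite number of steps, and $\beta$ is never higher than $S_n$. Let $\chi$ be the first time at which $X$ is within distance $R$ of $\dep\beta$. Since $S_n\in\dep\beta$, we have $\chi\le\tau_n$. We shall show that, on average over $n$, the possible positions of $\chi$ have total probability $O(\eps)$.

For $t\le t_0<n$ we have $\ph(S_n)-\ph(X_t)\ge(n-t_0)/B$. Conditioning on $X$ and applying Lemma \ref{hit} to the sites within distance $R$ of $X_0,\dots,X_{t_0}$ gives
\begin{equation}\label{early}
Q[W,\ \chi\le t_0]=o(1)\quad\text{as $a\to\infty$, uniformly in }n\in(N/2,N].
\end{equation}

If $\chi>t_0$, there is $i\in\{1,\dots,n\}$ with $\tau_{n-i}<\chi\le\tau_{n-i+1}$. Let $m$ be the power of two with $m\le i<2m$. Then
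\[\chi\le\tau_{n-m+1},\qquad n-2m\le I(\chi)\le I(\tau_n),\qquad \ph(S_n)-\ph(X_\chi)\le\ph(S_n-S_{(n-2m)\vee0}).\]
By (\ref{quantile}), the last term exceeds $h_m$ with $\hP$-probability at most $\eta_m$. For $m\le n$ let $W_{n,m}$ be the part of $W\cap\Omega_n$ on which $\chi\le\tau_{n-m+1}$ and the time $t=\chi$ satisfies
\begin{gather}
t_0<t<D,\qquad n-2m\le I(t)\le n+m_0,\label{clock}\\
V(t)\le\eta^{-2},\qquad\ph(z)\le\ph(X_t)+h,\label{close}
\end{gather}
with $z=S_n$. For $m>n$ put $W_{n,m}:=\emptyset$. From (\ref{m0}), (\ref{trunc}), (\ref{early}) and Lemma \ref{mart} we obtain
\begin{equation}\label{split}
p^2\le C\eps+o(1)+\sum_mQ[W_{n,m}],
\end{equation}
uniformly in $n$.

To estimate $Q[W_{n,m}]$, define
\[q(x):=P_{x,\om}\big[X\text{ enters }\{\ph\le0\}\text{ and does so before entering }\{\ph>\ph(x)+h\}\big].\]
Under $P$, let $T_{n,m}$ be the first time $t$ which satisfies (\ref{clock}) and $q(X_t)\ge\eta^3$. For fixed $\om$ this is a stopping time.

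\begin{lemma}\label{transfer}
$Q[W_{n,m}]\le\eta^{-2}\big(P[T_{n,m}<\infty]+\eta^3/\kappa\big)$.
\end{lemma}

\begin{proof}
Let $m\le n$. For $\ph(z)>0$ let $\Pi_z$ be the set of pairs $(\gamma,\beta)$ of finite paths of positive weight with the following properties. The path $\beta$ starts at $z$, is never higher than $z$, and ends at its first entrance into $\{\ph\le0\}$. The path $\gamma$ starts at 0 and ends at the first time $t$ at which it is within distance $R$ of $\dep\beta$. At this time it satisfies (\ref{clock}) and (\ref{close}), which for given $z$ are conditions on $\gamma$ alone. By (\ref{post}),
\begin{equation}\label{pairs}
Q[W_{n,m}]\le\sum_z\sum_{(\gamma,\beta)\in\Pi_z}w(\gamma)\,w(\beta)\,M_z(\gamma).
\end{equation}

Now take a \emph{single} environment $\om$ and, given $\om$, independent walks $X$ from 0 and $Y^z$ from each $z$. We still write $P$ and $E$ on this larger space. For $(\gamma,\beta)\in\Pi_z$ the sets $\dep\gamma$ and $\dep\beta$ are separated. So by (\ref{prod}), $w(\gamma)w(\beta)$ is the probability that $X$ begins with $\gamma$ and $Y^z$ begins with $\beta$. For fixed $z$ these events are disjoint. Call their union $F_z$, and put
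\[M_z^*:=\sup\{M_z(t):t\ge0,\ V(t)\le\eta^{-2}\},\qquad\sup\emptyset:=0.\]
This is a function of the path $X$ only. Since $V$ is nondecreasing, $\sum_zM_z^*\le\eta^{-2}$. By (\ref{pairs}),
\begin{equation}\label{shared}
Q[W_{n,m}]\le\sum_zE[M_z^*;F_z]\le\eta^{-2}P[T_{n,m}<\infty]+\sum_zE[M_z^*;F_z,\,T_{n,m}=\infty].
\end{equation}

Let $U_z(\om)$ be the set of sites $y$ with $\ph(y)\le\ph(z)$ for which there is $x$ with
\[|x-y|\le R,\qquad\ph(z)\le\ph(x)+h,\qquad q(x)<\eta^3.\]
Starting from such a $y$, the quenched probability of entering $\{\ph\le0\}$ before $\{\ph>\ph(z)\}$ is at most $q(x)/\kappa\le\eta^3/\kappa$. This is clear if $y=x$, and otherwise follows from $\om(x,y)\ge\kappa$.

On $F_z\cap\{T_{n,m}=\infty\}$ the endpoint $x$ of $\gamma$ has $q(x)<\eta^3$. So $Y^z$ visits $U_z$, and after its first visit it enters $\{\ph\le0\}$ before $\{\ph>\ph(z)\}$. The latter event depends only on $\om$ and $Y^z$. By the strong Markov property, its probability given $\om$ and $X$ is at most $\eta^3/\kappa$. Hence the last sum in (\ref{shared}) is at most $\eta^{-2}\eta^3/\kappa$.
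\end{proof}

It remains to bound $P[T_{n,m}<\infty]$. Here we gain a factor $m/N$ by averaging over $n$, because a walk that leaves $\Gamma$ can be counted only for those $n$ which are close to $I(D)$.

\begin{lemma}\label{average}
The average of $P[T_{n,m}<\infty]$ over the integers $n\in(N/2,N]$ is at most $C\eta^3$.
\end{lemma}

\begin{proof}
Put $L:=\lceil4m/(p\eta)\rceil$ and $J:=\lceil\eta^{-2}\rceil$. By (\ref{quantile}) and Lemma \ref{regen}, the $L$-th record $\rho_L$ satisfies
\[\hP[\ph(X_{\rho_L})\ge h]\ge\eta-\hP[\zeta_1+\dots+\zeta_{2m}>L]\ge\eta/2.\]
So by (\ref{restart}), at any record the conditional probability that $L$ more records occur and raise the height by at least $h$ is at least $p\eta/2$. Let $\sigma:=\inf\{t:I(t)=n+m_0+1\}$. This is an $(\F_t)$-stopping time, and it is a record if it is finite. Considering $J$ successive groups of $L$ records gives
\begin{equation}\label{slow}
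P[\sigma<\infty,\text{ and $JL$ later records are lower than }\ph(X_\sigma)+h]\le(1-p\eta/2)^J\le C\eta^6.
\end{equation}

Write $T=T_{n,m}$. By the quenched strong Markov property and the definition of $q$,
\[\eta^3P[T<\infty]\le P\big[T<D<\infty,\ \ph(X_t)\le\ph(X_T)+h\text{ for }T\le t\le D\big].\]
On the event on the right, $D>t_0$ and $I(D)\ge n-2m$. If in addition $I(D)>n+m_0+JL$, then $T<\sigma\le D$ and there are at least $JL$ records in $(\sigma,D]$. Since $\ph(X_\sigma)>\ph(X_T)$, the event in (\ref{slow}) then occurs. Therefore
\[\eta^3P[T_{n,m}<\infty]\le P\big[t_0<D<\infty,\ n-2m\le I(D)\le n+m_0+JL\big]+C\eta^6.\]
A given value of $I(D)$ satisfies these inequalities for at most $2m+m_0+JL+1\le Cm_0m\eta^{-3}$ values of $n$. By (\ref{t0}), the average of the first term on the right is thus at most $C\eps^9(m/N)\eta^{-3}=C\eta^6$.
\end{proof}

By Lemmas \ref{transfer} and \ref{average}, the average of $Q[W_{n,m}]$ over $n$ is at most $C\eta_m$. Averaging (\ref{split}) over $n$ and letting $a\to\infty$ gives $p^2\le C\eps$. Since $\eps$ was arbitrary and $p>0$, this is a contradiction. Theorem \ref{main} is proved.\hfill$\Box$

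\section{A law of large numbers without ellipticity}

We prove Corollary \ref{lln}, following the division into two cases made for elliptic nearest-neighbor walks in \cite{SZ99,Ze02}. Here $R=0$, and the jumps are bounded by $\varrho$. Let $\ell$ be a coordinate vector or its negative. By Theorem \ref{main} it suffices to prove two statements: $\ph(X_t)/t$ has a deterministic a.s.\ limit if $P[A_\ell]=1$, and $\limsup_t\ph(X_t)/t\le0$ a.s.\ if $P[A_\ell]=0$.

Suppose $P[A_\ell]=1$ and take $\Gamma:=\{\ph>0\}$. Almost surely the path shifted to its last time of minimal height has $D=\infty$. So $p_+>0$ by (\ref{null}), and the proof of Lemma \ref{regen} applies unchanged. We have $\hE[\ph(S_1)]\le\varrho\hE[\zeta_1]<\infty$, and $\ph(S_i)\le\ph(X_t)\le\ph(S_{i+1})$ for $\tau_i\le t\le\tau_{i+1}$. By the strong law of large numbers, $\hP$-a.s.\ $\ph(X_t)/t\to\hE[\ph(S_1)]/\hE[\tau_1]$, where the limit is 0 if $\hE[\tau_1]=\infty$. By (\ref{null}) the same holds $P$-a.s.

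Now suppose $P[A_\ell]=0$. Each record raises the maximal height by at most $\varrho$, so it suffices to show that the records a.s.\ have density zero. For integers $1\le k\le L$, call $t$ a $(k,L)$-\emph{time} if it is a record and $\ph(X_{t+u})-\ph(X_t)\ge u/k$ for all $k\le u\le L$. At a record $t$, the rows above $X_t$ are independent of the past. Summing over the position at time $t+k$, we see that given $\F_t$ the probability that $t$ is a $(k,L)$-time is at most
\[\delta_{k,L}:=\sum_{|y|\le k\varrho}P_y\big[\ph(X_u)\ge(u+k)/k\text{ for }0\le u\le L-k\big].\]
Since $P[A_\ell]=0$, we have $\delta_{k,L}\to0$ as $L\to\infty$. Apply the strong law for bounded martingale differences on each residue class modulo $L$. It shows that a.s., for all $k$ and $L$, the $(k,L)$-times have upper density at most $\delta_{k,L}$.

Fix a path with this property, and suppose that its records have positive upper density. The pairs $(\ph(X_t)-\ph(X_{t-1}),\mathbf 1\{t\text{ is a record}\})$ form a sequence in a finite alphabet. Along a suitable subsequence, the frequencies of all finite patterns converge to the law of a stationary sequence of increments and marks in which time 0 is marked with positive probability. In this sequence, the height gain between successive marks is at least 1.

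By the ergodic theorem, a.s.\ on the event that 0 is marked, the marks have positive density and the height has an asymptotic speed. This speed is therefore positive. So for some $k$ there is a probability $\alpha>0$ that 0 is marked and the height gain after $u$ steps is at least $u/k$ for all $u\ge k$. Then the $(k,L)$-times of our path have upper density at least $\alpha$ for every $L$. This contradicts $\delta_{k,L}\to0$.\hfill$\Box$

\section{A finitely dependent counterexample}

Part (a) of Theorem \ref{main} needs no ellipticity, and part (b) allows dependence. The two relaxations cannot be combined, even for bounded jumps.

Holroyd and Liggett \cite{HL16} constructed a stationary, 1-dependent random coloring of $\Z$ with colors $1,2,3,4$ in which neighbors always have different colors. Call a site a \emph{peak} if its color exceeds the colors of both neighbors. Consecutive peaks are at distance at least 2 and at most 6. From a peak, let the walk jump to the next peak on the right. From any other site, let it jump to the next site on the left which is not a peak.

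This environment is stationary and finitely dependent, and its jumps are bounded by 6. The walk tends to $+\infty$ exactly when it starts at a peak. Hence
\[1/6\le P_0[A_1]\le1/2.\]
Independent copies on the lines parallel to the first coordinate axis give the same example in every dimension.

\medskip
\noindent{\bf Open problems:} (1) Does Theorem \ref{main}(b) remain true with ellipticity in place of uniform ellipticity? (2) Zerner \cite{Ze07} asked how far finite dependence can be relaxed for uniformly elliptic environments. Our proof uses exact independence in (\ref{prod}) and does not answer this. Is exponential mixing sufficient?

\end{document}
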